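\documentclass[a4paper,leqno,11pt]{article}
\usepackage{amssymb,amsmath}
\def\KK{{\mathbb K}}\def\OO{{\cal O}}\def\ZZ{{\mathbb Z}}\def\QQ{{\mathbb Q}}\def\RR{{\mathbb R}}
\def\Fr{{\rm Fr}}\def\vol{{\rm vol}}\def\Hom{{\rm Hom}}\def\XX{{\cal X}}\def\LL{{\cal L}}
\def\la{\langle}\def\ra{\rangle}\def\sfb{{\sf b}}\def\bt{{\bf t}}
\begin{document}
\sloppy

\title{On the distribution of slopes of automorphic forms on unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract } We determine the limit distribution of the $p$-adic Newton polygons of automorphic forms of fixed level and growing weight on a definite unitary group, at a split place of hyperspecial level. The rank $n$ and the prime $p$ are arbitrary. If the weight grows in a regular direction $\lambda$, the density of the normalized slopes at $\nu$ is the asymptotic multiplicity of $V_{p\nu/(p-1)}$ in $V_\lambda\otimes V_{\nu/(p-1)}$. For $n=2$ this is the distribution conjectured by Gouv\^ea. As a consequence we obtain an asymptotic formula for the dimension of the slope subspaces.

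\vspace{0.8cm}
\centerline{\bf\large Introduction}

{\bf (0.1) } The Gouv\^ea--Mazur Conjecture [G-M] predicts, among other things, that the number of eigenforms of slope at most $\beta$ is bounded independently of the weight. After work of Hida and Buzzard [Bu], Mahnkopf [M1] proved this for all split reductive groups by truncating highest weight modules. The sequel [M2] makes the bound polynomial in $\beta$, and Ye [Y] bounds the Newton polygons for definite unitary groups from both sides. These results are inequalities. They do not say how many forms of a given slope there are.

For ${\rm GL}_2$, Gouv\^ea [G] conjectured that the slopes in weight $k$ and level prime to $p$, divided by $k$, become uniformly distributed in $[0,\frac1{p+1}]$. Liu, Truong, Xiao and Zhao [LTXZ] deduced this from the ghost conjecture for $p\ge11$ and residual representations which are reducible and very generic at $p$; see [W] for further cases of the ghost conjecture. In higher rank there are some computations (cf. [Lo]), but we know of no published conjecture.

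\medskip
{\bf (0.2) } In this article we find and prove the law in arbitrary rank $n\ge2$. Let $F/F^+$ be a CM extension unramified at all finite places. Let ${\bf G}/F^+$ be a unitary group in $n$ variables, compact at the infinite and quasi-split at the finite places. Let ${\mathfrak p}$ be a place of $F^+$ which splits in $F$ and has $F^+_{\mathfrak p}=\QQ_p$. Fix a level $U=\prod U_w$ which is hyperspecial at the inert places, has $U_{\mathfrak p}={\rm GL}_n(\ZZ_p)$ and acts freely on ${\bf G}(F^+)\backslash{\bf G}({\mathbb A}^\infty)$.

Let $M$ be the space of automorphic forms of level $U$ with weight $V_\lambda$ at the embedding belonging to ${\mathfrak p}$ and an irreducible weight $\Lambda$ at the other embeddings (cf. (6.1)). For an eigenform $f$ let ${\bf s}(f)\in\RR^n$ be the decreasing sequence of the valuations of its Satake parameters at ${\mathfrak p}$.

Let ${\cal P}_\lambda$ be the Gelfand--Tsetlin polytope of $\lambda$. We view its points as real tableaux $a=(a_{rj})_{r\le j}$, where $a_{rj}$ is the number of entries $j$ in row $r$. Put
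$$
\nu_j(a)=\sum_ra_{rj},\qquad\varepsilon_j(a)=\max_{1\le r\le j+1}\Big(\sum_{r'\le r}a_{r',j+1}-\sum_{r'<r}a_{r'j}\Big),
$$
$$
{\cal P}_{\lambda,p}=\{a\in{\cal P}_\lambda:\ (p-1)\,\varepsilon_j(a)\le\nu_j(a)-\nu_{j+1}(a)\ \mbox{ for }1\le j<n\}.
$$
Let ${\sf m}_{\lambda,p}$ be the image under $a\mapsto\nu(a)$ of the uniform probability measure on ${\cal P}_{\lambda,p}$. Its density at $\nu$ is proportional to the scaling limit of the Littlewood--Richardson number $[V_\lambda\otimes V_{\nu/(p-1)}:V_{p\nu/(p-1)}]$ (cf. (1.4)).

\medskip
{\bf Theorem } (cf. (7.2)). {\it Let $N\to\infty$. Assume that $\lambda/N$ tends to a strictly dominant $\lambda_\infty\in\RR^n$ and that the weights of $\Lambda$ are $O(N)$. Then the vectors ${\bf s}(f)/N$, where $f$ runs over an eigenbasis of $M$, become equidistributed with respect to ${\sf m}_{\lambda_\infty,p}$.}

\medskip
For $n=2$ and $\lambda=(k,0)$ the inequality defining ${\cal P}_{\lambda,p}$ reads $\nu_2\le k/(p+1)$, which is Gouv\^ea's law. In general put $s=n(n-1)/2$, let $\rho$ be half the sum of the positive roots and fix a strictly dominant $\xi$. Let $M^{\le\beta}$ be spanned by the eigenforms with $\la\lambda+\rho-{\bf s}(f),\xi\ra\le\beta$.

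\medskip
{\bf Corollary } (cf. (7.3)). {\it 1.) Let $\beta=\gamma N$ with $\gamma>0$ fixed. Then $\dim M^{\le\beta}/\dim M$ tends to ${\sf m}_{\lambda_\infty,p}\{\nu:\la\lambda_\infty-\nu,\xi\ra\le\gamma\}$. If $\gamma$ is small enough, then
$$
\dim M^{\le\beta}\ \sim\ h_{\rm Iw}\,\dim\Lambda\ \frac{\beta^s}{s!\,\prod_{r<j}(\xi_r-\xi_j)},
$$
where $h_{\rm Iw}$ is the class number of ${\bf G}$ for the subgroup of $U$ of Iwahori level at ${\mathfrak p}$.

2.) For all but $o(\dim M)$ eigenforms, ${\bf s}(f)/N$ lies within $o(1)$ of the polytope of those $\nu$ for which $(p-1)\lambda_\infty$, $\nu$, $p\nu$ are the spectra of Hermitian matrices $A$, $B$, $A+B$.}

\medskip
The first part says that the number of lowering monomials of height at most $\beta$, which underlies the truncation in [M1], is the exact asymptotic count. By the second part, the higher rank form of Gouv\^ea's bound $k/(p+1)$ is given by Horn's inequalities.

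\medskip
{\bf (0.3) } The truncating submodule of [M1] is cut out of a lattice by a norm $\|p^{-\eta}v\|$. We truncate at all rational flags at once, using $[v]_\eta=\max_k\|p^{-\eta}kv\|$ with $k\in{\rm GL}_n(\ZZ_p)$. These norms give a Hodge bound for the Hecke operators $T_i$ at ${\mathfrak p}$. The difficulty is to show that the Newton polygons attain it. This rests on three facts.

\medskip
{\bf Proposition A } (cf. (3.4)). {\it The norm $[\ ]_{\omega_i}$, the standard norm and the dual of $[\ ]_{\omega_i}$ lie asymptotically on a straight line. Their relative position is described by ${\sf m}_{\lambda_\infty,p}$.}

\medskip
We obtain this by pulling back the Peter--Weyl decomposition along a lift of the Lang isogeny.

\medskip
{\bf Proposition B } (cf. (6.2)). {\it The elementary divisors of $T_i$ asymptotically attain the Hodge bound.}

\medskip
The Lang map reduces this to a property of Littlewood--Richardson spaces, which we prove by deforming spaces of polynomials with prescribed Wronskian. Propositions A and B determine the elementary divisors of $T_i^m$ for $m$ of size $\log^2N$. We pass to eigenvalues by

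\medskip
{\bf Proposition C } (cf. (6.4)). {\it Outside a negligible subspace, the congruences between eigenforms in $M$ have total length $O(N\log N\dim M)$.}

\medskip
{\bf (0.4) } For $n=2$ the Hodge bound, and its relation to Gouv\^ea's conjecture, are due to Wan, Xiao and Zhang ([WXZ], Remark 4.9); Lemma (3.3) is a form of their argument. The contour in (2.4) imitates the Hodge--Newton decomposition. Section 4 rests on the universal Pl\"ucker coordinates of Karp and Purbhoo [K-P], which extend [MTV]. It also uses the bounds of Dwork and Robba [D-R], and the familiar fact that an irreducible logarithmic connection bounds the instability of a bundle. The almost orthogonality in (6.3) follows Duke and Kowalski [D-K] and Brumley [Br]. It replaces the Sturm bound in the usual estimate for the discriminant of a Hecke algebra.

\medskip
{\bf (0.5) } Sections 1 to 5 are local. The assumptions on $F$, and on ${\bf G}$ and $U$ at the non-split places, serve only to quote base change in (6.3). We do not treat singular directions $\lambda_\infty$, and the Theorem makes no assertion about local constancy in the weight.

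\section{Normed representations}

{\bf (1.1) Notations. } Let $\KK\supset\QQ_p$ be algebraically closed and spherically complete, with value group $\RR$, ring of integers $\OO$ and residue field of infinite transcendence degree. Fix a homomorphism $t\mapsto p^t$ from $\RR$ to $\KK^*$ which extends the integral powers of $p$ and has $|p^t|=p^{-t}$. Put $p^\eta={\rm diag}(p^{\eta_j})$ for $\eta\in\RR^n$.

\begin{itemize}
\item $G={\rm GL}_n$ and $K=G(\ZZ_p)$. The letter $L$ denotes a block diagonal Levi subgroup, possibly $G$. The $X_j$ are the simple root vectors, and $\check g$ is the inverse transpose of $g$.
\item $\omega_j=(1^j,0^{n-j})$, and $\mu=\sum_{j\le n}\mu(j)\omega_j$. The irreducible $L$-module of highest weight $\mu$ is $V^L_\mu$. It has highest vector $v_\mu$, and its dual has lowest vector $v_\mu^*$.
\item A pairing of $L$-modules is {\it contravariant} if $\la\check gv',gv\ra=\la v',v\ra$. Each $V^L_\mu$ carries such a form with $\la v_\mu,v_\mu\ra=1$.
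\item Implied constants and the positive constants $c,C,\epsilon$ do not depend on $N$, and may change from line to line. We write $x\lesssim y$ for $x\le N^{O(1)}y$.
\end{itemize}

A {\it normed $L$-module} is an algebraic representation $V$ over $\KK$ with an $L(\OO)$-invariant ultrametric norm. Its unit ball is $V^\circ$, and its {\it degree} is the maximal size of its weights. All degrees are $O(N)$. Weight spaces are orthogonal, and divided powers of root vectors have norm $\le1$. We put
$$
\|v\|_\eta=\|p^{-\eta}v\|,\qquad[v]_\eta=\max_{k\in L(\ZZ_p)}\|kv\|_\eta .
$$
Suppose $\eta$ lies in the alcove ${\cal A}=\{\eta\mbox{ dominant},\ \eta_1-\eta_n\le1,\ |\eta_j|\le1\}$. Then $\|\ \|_\eta$ is invariant under the lower Iwahori subgroup, so $k$ need only run over ${\sf f}_L$ representatives, where ${\sf f}_L$ is the number of ${\mathbb F}_p$-points of the flag variety of $L$.

\bigskip
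{\bf (1.2) Lemma. } {\it Let $V$ be a normed $L$-module.

a) The equivariant projection ${\rm Av}:V\to V^L$ has norm $\lesssim1$.

b) Two invariant norms on $V^L_\mu$ with $\|v_\mu\|=1$ agree up to $N^{O(1)}$. In particular the contravariant form and its inverse have norm $\lesssim1$.

c) $V$ is a direct sum of irreducible modules, with inclusions and projections of norm $\lesssim1$.

d) An equivariant map $\Phi:V^L_\kappa\otimes(V^L_\mu)^*\to V$ satisfies $\|\Phi\|\lesssim\|\Phi(v_\kappa\otimes v_\mu^*)\|$.}

\medskip
{\it Proof. } a) On the zero weight space ${\rm Av}$ is the extremal projector. By [AST] it is an ordered product, over the positive roots $\alpha$ of $L$, of the operators $\sum_r(-1)^r\binom{r+{\rm ht}\,\alpha}{r}^{-1}X_{-\alpha}^{(r)}X_\alpha^{(r)}$. The binomial coefficients which occur are integers of size $N^{O(1)}$.

b) The projection to the highest weight line has norm $1$ between any two such norms, and its average is ${\rm id}/\dim V^L_\mu$.

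c) Let $\iota:V^L_\mu\to V$ have norm $1$. By b) there is a functional $\ell$ of norm $\lesssim1$ with $\ell(\iota v_\mu)=1$. Averaging $v_\mu\otimes\ell$ gives a retraction of $\iota$ of norm $\lesssim1$. So the basis of $\Hom_L(V,V^L_\mu)$ dual to an orthonormal basis of $\Hom_L(V^L_\mu,V)$ has norms $\lesssim1$.

d) By b) we may assume that the unit balls of both factors are spanned by the orbits of $v_\kappa$ and $v^*_\mu$. Pairs of opposite flags are dense over the residue field. Hence the orbit of $v_\kappa\otimes v_\mu^*$ spans the unit ball of the tensor product. \hfill$\Box$

\bigskip
{\bf (1.3) The space of norms } (cf. [B-E], sections 1--3). Two norms $x,y$ on a space of dimension $d$ have a common orthogonal basis. Let $u_1\ge\dots\ge u_d$ be the values of $\log_p(y/x)$ on this basis. Then $h_r(x,y)=u_1+\dots+u_r$ is the maximum of $\log_p(y/x)$ on the $r$-th exterior power. Put $\vol(x,y)=h_d(x,y)$. We omit $x$ when it is the standard norm. The distance
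$$
{\rm dist}(x,y)=N^{-1}\big({\textstyle\frac1d\sum u_j^2}\big)^{1/2}
$$
is CAT(0). Geodesics are given by log-linear interpolation in a common orthogonal basis. Logarithms of norms of vectors and of operators are convex along geodesics, and so is $h_r$.

We write $x\approx y$ if ${\rm dist}(x,y)=O(N^{-\epsilon})$. By the minimax description of the $u_j$ this holds as soon as
$$
\begin{array}{l}
u_j=O(N),\qquad\vol(x,y)=O(N^{1-\epsilon}d),\qquad\mbox{and}\\
y\lesssim x\ \mbox{ on a subspace of codimension }O(N^{-\epsilon}d).
\end{array}\leqno(1)
$$

\medskip
{\bf (1.4) The measure. } From now on $\lambda$ is as in the Theorem, $D=\dim V_\lambda\asymp N^s$ and ${\sf m}={\sf m}_{\lambda_\infty,p}$. Let $B$ be the dual canonical basis of $V_\lambda$. It is indexed by the integral points of ${\cal P}_\lambda$ and spans a $G(\OO)$-stable lattice. The element ${\bf b}$ has weight $\nu({\bf b})$, and $\ker X_j^{m+1}$ is spanned by the ${\bf b}$ with $\varepsilon_j({\bf b})\le m$ (cf. [K], section 5). We take $B$ to be orthonormal, and scale the contravariant form of $V_\lambda$ to have norm $1$. Put
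$$
B_\delta=\{{\bf b}\in B:\ (p-1)\varepsilon_j({\bf b})\le\nu({\bf b})(j)+\delta\ \mbox{ for }j<n\}.
$$
By [PRV], evaluation at $v_\kappa\otimes v_\mu^*$ gives an isomorphism
$$
\Hom_L(V^L_\kappa\otimes(V^L_\mu)^*,V_\lambda)\cong\la\,{\bf b}:\ \nu({\bf b})=\kappa-\mu,\ \varepsilon_j({\bf b})\le\mu(j)\mbox{ if }X_j\in{\rm Lie}\,L\,\ra.\leqno(2)
$$

{\bf Lemma. } {\it For $0\le\delta=o(N)$ we have $\#B_\delta=D/{\sf f}_G+O((\delta+1)D/N)$, and the $\nu({\bf b})/N$ with ${\bf b}\in B_\delta$ become equidistributed with respect to ${\sf m}$.}

\medskip
{\it Proof. } The highest tableau satisfies the inequalities defining ${\cal P}_{\lambda,p}$ with a margin $\ge cN$. So $B_\delta$ lies in a dilate of ${\cal P}_{\lambda,p}$ by the factor $1+O(\delta/N)$. Counting lattice points, we only have to show that ${\cal P}_{\lambda,p}$ has relative volume $1/{\sf f}_G$ in ${\cal P}_\lambda$.

Let $m(\nu)$ be the density of the image of the uniform probability measure on ${\cal P}_\lambda$, i.e. the scaling limit of the weight multiplicities. By (2), the number of ${\bf b}\in B_0$ of dominant weight $\nu$ is $[V_\lambda\otimes V_\mu:V_{\mu+\nu}]$ with $\mu(j)=\lfloor\nu(j)/(p-1)\rfloor$. By the Brauer--Klimyk formula its scaling limit is $\sum_{w\in S_n}{\rm sgn}(w)\,m\big(\frac{p\nu-w\nu}{p-1}\big)$. This function is $S_n$-invariant. By Molien's formula, its integral over the dominant cone is therefore
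$$
\frac{(p-1)^n}{n!}\sum_w\frac{{\rm sgn}(w)}{\det(p-w\,|\,\RR^n)}=\prod_{j=1}^n\frac{p-1}{p^j-1}=\frac1{{\sf f}_G}.\qquad\Box
$$

\section{The Lang map and Frobenius vectors}

{\bf (2.1) Shifting the contour. } Let $|g|$ be the largest absolute value of an entry of $g$ or $g^{-1}$, and let $L_R$ be the affinoid $\{|g|\le R\}$. On $\KK[L]$ we use the sup norm over $L_1=L(\OO)$ and the degree in the entries of $g$ and $g^{-1}$. Let $\int$ be the invariant functional with $\int1=1$. By (1.2) it has norm $m^{O(1)}$ in degree $m\ge2$. So it extends continuously to analytic functions on $L_R$ for every $R>1$.

Let $\Fr(g)$ be the entrywise $p$-th power of $g$, and put $\LL(g)=\Fr(g)g^{-1}$. We shall use finitely many polynomial identities which hold modulo $p$, such as $\Fr(gh)\equiv\Fr(g)\Fr(h)$. We fix $R_0>1$ so close to $1$ that they hold up to errors of size $\le p^{-1/2}$ for all arguments occurring below.

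On $L_{R_0}$ the map $\LL$ is then \'etale, because $d\Fr\equiv0\bmod p$. Moreover $|g|^p=|\Fr(g)|\le|\LL(g)|\,|g|$. Fix $1<R<R_0$. The preimage ${\cal U}\subset L_{R_0}$ of $L_R$ is contained in $L_R$. Hence $\LL:{\cal U}\to L_R$ is a proper map of affinoids, so it is finite \'etale. Define $\varphi^\natural$ by ${\rm Tr}_\LL(\varphi\,dg)=\varphi^\natural dg$, where $dg$ is an invariant top form. Thus $\varphi^\natural(u)=\sum_{\LL(g)=u}\varphi(g)/J(g)$ with a fixed unit $J$.

\medskip
{\bf Lemma. } {\it 1.) There is a constant $c_L\in\KK^*$ with $\int\varphi^\natural=c_L\int\varphi$ for all analytic $\varphi$ on $L_{R_0}$.

2.) Let $|y|\le\sqrt R$ and let ${\cal Z}\subset L(\OO)$ have Zariski dense reduction. For $\varphi$ of degree $O(N)$ and any fixed $A$,
$$
\Big|\int\varphi\Big|\lesssim\max\Big(\sup\{|\varphi(g)|:\ g\in{\cal U},\ \LL(g)\in y{\cal Z}\},\ p^{-AN}\|\varphi\|\Big).
$$}

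{\it Proof. } 1.) The trace preserves exact forms, so $\varphi\mapsto\int\varphi^\natural$ kills all Lie derivatives. On $\KK[L]$ it is therefore a multiple of $\int$, and the same holds on $L_{R_0}$ by density. It is not zero, since $J^\natural$ is the degree of $\LL$.

2.) The function $\psi(u)=\varphi^\natural(yu)$ has integral $c_L\int\varphi$, and it is bounded by $p^{O(N)}\|\varphi\|$ on $L_{\sqrt R}$. So $\psi=\sum\psi_m$ with $\deg\psi_m\le m$ and $\|\psi_m\|\le p^{O(N)}R^{-m/2}\|\varphi\|$. Cutting the sum at a large multiple of $N$ gives $|\int\psi|\lesssim\max(\|\psi\|,p^{-AN}\|\varphi\|)$. Finally, $\|\psi\|$ is attained on ${\cal Z}$. \hfill$\Box$

\bigskip
{\bf (2.2) Frobenius vectors. } For $L$-dominant $\mu$ put $A_\mu=A^L_\mu=V^L_{p\mu}\otimes(V^L_\mu)^*$ and $e_\mu=v_{p\mu}\otimes v^*_\mu$. We identify $\bt\in A_\mu$ with the function $\bt(g_1,g_2)=\la e_\mu,(g_1\otimes g_2)\bt\ra$ on $L\times L$, and use the sup norm. By the Borel--Weil theorem, multiplication of functions gives equivariant maps $A_\mu\otimes A_{\mu'}\to A_{\mu+\mu'}$.

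Let $\Delta_I$ be the minor with columns $I$ and the first $|I|$ rows, and put $\Delta_j=\Delta_{\{1,\dots,j\}}$. By the Cauchy--Binet formula,
$$
\theta_j(g_1,g_2):=\sum_{|I|=j}\Delta_I(g_1)^p\,\Delta_I(\check g_2)\ \equiv\ \Delta_j(\Fr(g_1)g_2^{-1})\pmod p.\leqno(1)
$$
If $j$ ends a block of $L$, then $\theta_j$ is a character of $L\times L$. Hence
$$
\theta^\mu=\theta^\mu_L=\prod_j\theta_j^{\mu(j)}\in A_\mu
$$
is defined. A {\it Frobenius vector} of width $\delta$ in a normed $L$-module $V$ is a vector
$$
v=\Phi(\theta^\mu\otimes w),
$$
where $W$ is a normed $L$-module of degree $\le\delta$, $w\in W^\circ$, and $\Phi:A_\mu\otimes W\to V$ is equivariant of norm $\le1$. We call $\nu=(p-1)\mu$ its {\it label}. We always assume $\mu=O(N)$ and $\log N\le\delta=O(N)$. ``Small $\eta$'' means that $\eta$ lies in a fixed, sufficiently small neighbourhood of $0$.

\bigskip
{\bf (2.3) Lemma. } {\it Let $\eta$ be small and $L$-dominant, with centralizer $L'\le L$. For $k\in L(\ZZ_p)$ the tensor $p^{(p-1)\la\mu,\eta\ra}p^{-\eta}k\,\theta_L^\mu$ has norm $\le1$. For fixed $\eta$ it is congruent modulo $p^\tau$ to a sum of products $\theta_{L'}^{\mu-l}r_l$, where $l=O(\tau)$, the weights $l$ and $\mu-l$ are $L$-dominant, and $r_l\in(A^L_l)^\circ$.}

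\medskip
Here $A^{L'}_\mu\subset A^L_\mu$ is the $L'\times L'$-module generated by $e_\mu$.

\medskip
{\it Proof. } By (1) we have $k\theta_j\equiv\theta_j\bmod p$. The element $p^{-\eta}$ multiplies the term $I$ in (1) by $p^{-(p-1)\sum_I\eta}$, and the largest terms add up to $\theta_{L',j}$. So for $\mu=\omega_j$ our tensor is $\theta_{L',j}+r_j$ with $\|r_j\|\le p^{-c}$, where $c=c(\eta)>0$. If $j$ ends a block of $L$, it is a unit multiple of $\theta_j$. Now expand the product. \hfill$\Box$

\bigskip
{\bf (2.4) Proposition. } {\it Let $v\in V$ be a Frobenius vector of label $\nu$ and width $\delta$. Let $\la\ ,\ \ra$ be a contravariant pairing of norm $\le1$ on $V'\times V$, and let $\eta$ be small and $L$-dominant.

a) $[v]_\eta\le p^{\la\nu,\eta\ra+O(\delta)}$.

b) $|\la v',v\ra|\le p^{-\la\nu,\eta\ra+O(\delta)}\,[v']_\eta$ for all $v'\in V'$.

c) If $v'$ is a Frobenius vector of label $\nu'$ and width $\delta$, then $|\la v',v\ra|\le p^{-c|\nu-\nu'|+O(\delta)}$.

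d) Every element of $V^\circ$ is a combination, with coefficients $\lesssim1$, of Frobenius vectors of width $O(\log N)$. For all of them $W$ can be taken to be the module $W_0$ of functions on $L$ of degree $\le C\log N$.}

\medskip
{\it Proof. } a) follows from (2.3).

b) By continuity we may assume that $\eta$ is regular. The form $\la v',\Phi(\bt\otimes w)\ra$ is an $\OO$-combination of products $\ell'(v')\,\bt(a,b)\,\ell(w)$, with $a,b\in L(\OO)$ and functionals $\ell,\ell'$ of norm $\le1$. It equals its own average. After substituting $a^{-1}g$ for $g$, it therefore suffices to bound integrals of the form
$$
\int\ell'(\check gv')\,\theta^\mu(g,bg)\,\ell(gw).
$$
We apply (2.1) with $y=p^\zeta$, where $\zeta=(p-1)\eta$. Consider the matrices $a\in L(\OO)$ with entries $a_{rj}=p^{\max(\zeta_r-\zeta_j,0)/p}\,a'_{rj}$, where $a'$ is integral with unit diagonal. Then $\LL(ap^\eta)=p^\zeta u$ with $u=p^{-\zeta}\Fr(a)p^\zeta a^{-1}$. The reduction of $u$ is $\Fr(a'_+)(a'_-)^{-1}$, where $a'_\pm$ are the upper and lower triangular parts of $a'$. These reductions fill the big cell. We take the set of these $u$ for ${\cal Z}$.

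Let $g\in{\cal U}$ satisfy $\LL(g)=\LL(ap^\eta)$. Then $h=(ap^\eta)^{-1}g$ satisfies $\Fr(h)\equiv h\bmod p^{1/2}$. So $h$ is congruent modulo $p^{1/2}$ to some $k\in L(\ZZ_p)$, and $g\in L(\OO)p^\eta k$. This gives $|\ell'(\check gv')|\le[v']_\eta$. By (1) we have $|\theta_j(g,bg)|\le p^{-\la\omega_j,\zeta\ra}$, with equality if $j$ ends a block. Hence $|\theta^\mu(g,bg)|\le p^{-\la\nu,\eta\ra}$. Finally $|\ell(gw)|\le p^{O(\delta)}$, and b) follows.

c) After interchanging $v$ and $v'$ if necessary, there is a small $L$-dominant $\eta$ with $\la\nu-\nu',\eta\ra\ge c|\nu-\nu'|$. Combine a) and b).

d) By duality it suffices to find, for each functional $\ell$ of norm $1$, such a Frobenius vector $v$ with $|\ell(v)|\gtrsim1$. Choose $v_0\in V^\circ$ with $|\ell(v_0)|=1$ and put $\varphi(g)=\ell(g^{-1}v_0)$. The reduction of $\LL$ is the Lang isogeny, which is finite \'etale. Hence $\psi=(\varphi h)^\natural$ has norm $1$ for some $h$ in a fixed finite set of integral polynomials.

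As in (2.1), $\psi$ is a polynomial $\psi_1$ of degree $O(N)$ up to a negligible tail. Choose $u_0\in L(\OO)$ with $|\psi_1(u_0)|=1$. By the Peter--Weyl theorem,
$$
\psi_1(u_0)=\sum_\mu\dim V^L_\mu\int\psi_1(u)\,{\rm tr}(uu_0^{-1}|V^L_\mu).
$$
By (1.2) b) each trace is a combination, with coefficients $\lesssim1$, of functions $\chi(u)=\prod_j\Delta_j(\Fr(a)ub^{-1})^{\mu(j)}$ with $a,b\in L(\OO)$. So $|\int\psi\chi|\gtrsim1$ for some such $\chi$ with $\mu=O(N)$. By (2.1) this means $|\int\varphi h\,(\chi\circ\LL)|\gtrsim1$.

By (1), $\chi\circ\LL=\prod_j(\theta_j(ag,bg)+p\,r_j(g))^{\mu(j)}$ with integral $r_j$ of bounded degree. In the binomial expansion, a term with $l$ factors $pr_j$ contributes at most $p^{-l}(N+l)^{O(1)}$. Hence $|\int\varphi(g)w(g)\theta^{\mu'}(ag,bg)|\gtrsim1$ for some $\mu'$ and some $w\in W_0^\circ$. The map $\Phi(\bt\otimes w)=\int\bt(ag,bg)\,w(g)\,g^{-1}v_0$ is equivariant of norm $\lesssim1$. After rescaling it gives the required vector. \hfill$\Box$

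\bigskip
{\bf (2.5) Lemma. } {\it Let $W,W'$ have degree $\le\delta$, and let $w\in W^\circ$, $w'\in W'^\circ$. Let $\ell,\ell'$ be functionals of norm $\le1$ on $A_\mu\otimes W$ and $A_{\mu'}\otimes W'$ which are supported on the weights $\beta$ and $\beta'$ of the first factors $V^L_{p\mu}$ and $V^L_{p\mu'}$. Then
$$
\Big|\int\ell(g(\theta^\mu\otimes w))\;\ell'(\check g(\theta^{\mu'}\otimes w'))\Big|\le p^{-c|\beta-\beta'|+O(\delta)}.
$$}

{\it Proof. } Let $x=p^\eta$ with $\eta$ small. If we let $xg$ act in place of $g$ on the two first factors, the integral is multiplied by $p^{\la\beta-\beta',\eta\ra}$. The new integrand is an $\OO$-combination of functions
$$
\theta^\mu(axg,bg)\ \theta^{\mu'}(a'\check x\check g,b'\check g)\ r(g),
$$
with $r$ integral of degree $O(\delta)$. On the contour $\LL(g)\in\Fr(x)^{-1}L(\OO)$ the matrix $\Fr(xg)g^{-1}$ and its inverse transpose lie in $L(\OO)$. By (1), the first two factors have absolute value $\le1$ there. So the new integral is $\le p^{O(\delta)}$ by (2.1). Now choose $\eta$ in the direction of $\beta'-\beta$. \hfill$\Box$

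\section{Simultaneous truncation of irreducible representations}

From now on $V=V_\lambda$.

\bigskip
{\bf (3.1) Lemma. } {\it Let $v_1,\dots,v_r\in V$ be Frobenius vectors for $L$, of labels $\nu_j$ and width $\delta$. Assume $\|v_1\wedge\dots\wedge v_r\|\ge p^{-O(r\delta)}$. Then $[v_1\wedge\dots\wedge v_r]_\eta=p^{\sum\la\nu_j,\eta\ra+O(r\delta)}$ for small $L$-dominant $\eta$.}

\medskip
Here $[\ ]_\eta$ denotes the exterior power of the norm $[\ ]_\eta$ on $V$.

\medskip
{\it Proof. } The upper bound is (2.4) a). By (2.4) d) there are Frobenius vectors $v'_l$ of labels $\nu_l'$ with $|\det\la v_j,v'_l\ra|\ge p^{-O(r\delta)}$. One term of the determinant has at least this size. By (2.4) c) we may therefore renumber so that $\sum|\nu_j-\nu'_j|=O(r\delta)$. By (2.4) b) the determinant is at most $p^{-\sum\la\nu'_j,\eta\ra+O(r\delta)}[v_1\wedge\dots\wedge v_r]_\eta$. \hfill$\Box$

\bigskip
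{\bf (3.2) The norms near the vertex. } Now let $L=G$. Among the Frobenius vectors of (2.4) d) choose a basis $v_1,\dots,v_D$ whose determinant is maximal up to a factor $p$. This basis is orthonormal up to $N^{O(1)}$. For all $\eta\in\RR^n$ define the norm
$$
\flat_\eta\big({\textstyle\sum}c_jv_j\big)=\max_j|c_j|\,p^{\la\nu_j,\eta\ra}.
$$
Let $x^\vee$ denote the dual of a norm $x$ with respect to $\la\ ,\ \ra$.

\medskip
{\bf Proposition. } {\it For small dominant $\eta$ we have $[\ ]_\eta\approx\flat_\eta$, and the volumes differ by $O(D\log N)$. For all small $\eta$ we have $\flat_\eta^\vee\approx\flat_{-\eta}$.}

\medskip
{\it Proof. } We use the criterion of (1.3). The first claim follows from (2.4) a) and (3.1). By (2.4) c) we have $\flat_\eta^\vee\lesssim\flat_{-\eta}$. The relative volume of these two norms does not depend on $\eta$, and for $\eta=0$ it is $O(D\log N)$. \hfill$\Box$

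\bigskip
{\bf (3.3) The norms on the alcove. }

\medskip
{\bf Lemma. } {\it Let $\eta(j)\ge\eta_0>0$ for all $j<n$. The part of $v\in V$ which is supported on $B-B_\delta$ has $\eta$-norm $\lesssim p^{-\eta_0\delta/(p+1)}[v]_\eta$.}

\medskip
{\it Proof. } Fix $j$. By (1.2) c), applied to the Levi subgroup with root vector $X_j$, it suffices to consider a binary form $v$ of degree $l$ and norm $1$. Here we use that an equivariant map has the same norm for $\|\ \|_\eta$ as for $\|\ \|$.

The reduction of $v$ vanishes to order at most $l/(p+1)$ at one of the $p+1$ rational points. So for some $k\in{\rm SL}_2(\ZZ_p)$, the form $kv$ has a unit coefficient at a monomial $e_1^{l-m}e_2^m$ with $m\le l/(p+1)$. Therefore the term of $v$ at $e_1^{l-\varepsilon}e_2^\varepsilon$ has $\eta$-norm at most $p^{-\eta(j)(\varepsilon-l/(p+1))}[v]_\eta$. This term is killed by $X_j^{\varepsilon+1}$, and its weight $\nu$ satisfies $(p+1)\varepsilon-l=(p-1)\varepsilon-\nu(j)$. The claim follows from the description of $\ker X_j^{\varepsilon+1}$ in (1.4). \hfill$\Box$

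\medskip
{\bf Proposition. } {\it There are coordinates $c_1,\dots,c_D$ on $V$ and weights $\nu_j^\sharp$ with the following properties. The norms $\sharp_\eta=\max|c_j|p^{\la\nu^\sharp_j,\eta\ra}$ satisfy $[\ ]_\eta\approx\sharp_\eta$ for all $\eta\in{\cal A}$, and the volumes differ by $O(DN^{1/2}\log N)$. The $\nu^\sharp_j/N$, and also the $\nu_j/N$ of (3.2), become equidistributed with respect to ${\sf m}$.}

\medskip
{\it Proof. } Moving $\eta$ by $O(N^{-1/2})$ changes all norms by a factor $p^{O(N^{1/2})}$. So we may assume $\eta(j)\ge N^{-1/2}$ for $j<n$. Take $\delta=CN^{1/2}\log N$. By the Lemma, $[v]_\eta$ can be computed from the $B_\delta$-coordinates of the ${\sf f}_G$ vectors $kv$. By (1.4) there are $D+O(\delta D/N)$ such coordinates.

Choose $D$ of them which compute $[\ ]_\eta$ for one value of $\eta$. For every other $\eta$ the norms $[\ ]_\eta$ and $\sharp_\eta$ then agree up to $p^{O(N)}$, and they coincide where the discarded coordinates vanish. This proves the first assertion. The equidistribution of the $\nu_j^\sharp/N$ is (1.4).

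For small dominant $\eta$, including $\eta=0$, we now have $\flat_\eta\approx\sharp_\eta$. So the numbers $\la\nu_j,\eta\ra/N$ and $\la\nu_j^\sharp,\eta\ra/N$ have the same limit moments. Moments are polynomials in $\eta$, hence this holds for all $\eta$. \hfill$\Box$

\bigskip
{\bf (3.4) Proposition. } {\it Fix $i<n$ and a small $t_0>0$. Put $x_0=\|\ \|$, $x_1=[\ ]_{\omega_i}$ and $x_{-1}=x_1^\vee$. Let $\gamma_\pm$ be the geodesic from $x_0$ to $x_{\pm1}$, parametrized by $[0,1]$. Then $\gamma_\pm(t_0)\approx\flat_{\pm t_0\omega_i}$, and the midpoint of $x_{-1}$ and $x_1$ is $\approx x_0$.}

\medskip
{\it Proof. } By (3.3) and the convexity of the distance, $\gamma_+(t_0)\approx\sharp_{t_0\omega_i}\approx\flat_{t_0\omega_i}$. Dualizing and using (3.2) gives the statement for $\gamma_-$. Hence
$$
{\rm dist}(\gamma_-(t_0),\gamma_+(t_0))=2t_0\,{\rm dist}(x_0,x_1)+O(N^{-\epsilon}).
$$
By convexity, ${\rm dist}(x_{-1},x_1)\ge2\,{\rm dist}(x_0,x_1)-O(N^{-\epsilon})$. The CAT(0) inequality for the median gives the last claim. \hfill$\Box$

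\section{Wronskians and intertwining operators}

In sections 4 and 5 we fix $i<n$ and put $\omega=\omega_i$, $L={\rm GL}_i\times{\rm GL}_{n-i}$ and $\sfb=2n^2$.

\bigskip
{\bf (4.1) Spaces of polynomials. } Call a triple of weights $(\kappa,\mu,\lambda)$ {\it resonant} if
$$
\Big|\sum_I\kappa_j-\sum_{I'}\mu_j-\sum_{I''}\lambda_j\Big|\le C_0
$$
for some subsets $I,I',I''$ of the same cardinality $r$ with $0<r<n$. We take $C_0=5n^3$ in (4.1) and $C_0=10n^3$ afterwards. For a partition $\varrho$ with at most $n$ parts put $l(\varrho)=(\varrho_j+n-j)_j$, and let $|\varrho|$ be its sum. Choose $z_1,\dots,z_\sfb\in\OO$ with algebraically independent residues. Polynomials in $u$ carry the Gauss norm.

\medskip
{\bf Lemma. } {\it Let $(\kappa,\mu,\lambda)$ be a non-resonant triple of partitions of size $O(N)$. Let $Y$ be an $n$-dimensional space of polynomials, defined over an extension $K_Y\subset\KK$ of $\QQ(z)$ of degree $N^{O(1)}$. Assume that $Y$ has degrees $l(\kappa)$, vanishing orders $l(\mu)$ at $0$ and $l(\lambda)$ at $-1$, and monic Wronskian
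$$
w=u^{|\mu|}(u+1)^{|\lambda|}\prod_j(u+z_j).
$$
Put $\mu'=(\kappa_1,\dots,\kappa_i,\mu_{i+1},\dots,\mu_n)$. Then in the coefficient matrix of an orthonormal basis of $Y$, the minor with columns $l(\mu')$ has absolute value $\gtrsim1$.}

\medskip
{\it Proof. } {\it Step 1: two estimates.} Let $f=(f_a)$ be an orthonormal basis of $Y$. By [D-R], Theorem 3.1, we have $f^{(m)}/m!=\sum_{k<n}G_{m,k}f^{(k)}$, with rational functions $G_{m,k}$ of Gauss norm $\le\max(1,m)^{n-1}$. Some determinant $\det(f_a^{(m_k)}/m_k!)$ has norm $1$. It follows that ${\rm Wr}(f)=c_fw$ with $1\lesssim|c_f|\le1$.

For $x\in\{0,-1,\infty\}$ choose an orthonormal basis $f^x$ adapted to the flag given by the orders at $x$. The product of its leading coefficients at $x$, multiplied by an integer, has absolute value $|c_f|$. So each of these leading coefficients is $\gtrsim1$.

Next we show that $\partial_j=\partial/\partial z_j$ has norm $\lesssim1$ on $K_Y$. Adjoin the completed algebraic closure of $\QQ_p(z_l:l\ne j)$. We obtain the function field of a curve, with a valuation extending the Gauss valuation in $z_j$. Expand in the residue disc at a general point of the residue curve. This embeds the field isometrically into the fraction field of the bounded power series in a parameter $y$, on which $d/dy$ has norm $1$. The reduction of $z_j-z_j(0)$ has order $e\le[K_Y:\QQ(z)]$. Hence $\|dz_j/dy\|\ge|e|\ge1/e$, as required.

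\smallskip
{\it Step 2: passage to a limit.} Suppose the Lemma fails. Then there is a sequence of examples $(N_a,Y_a)$ in which the minor is at most $N_a^{-a}$. Take a non-principal ultraproduct of the fields $K_Y$. The elements of size $N^{O(1)}$ form a valuation ring. Call the elements of its maximal ideal negligible, and let $\Bbbk$ be its residue field.

Non-zero integers of size $N^{O(1)}$ are not negligible, so $\Bbbk$ has characteristic $0$. By Step 1 the $\partial_j$ act on $\Bbbk$. We obtain an $n$-dimensional $\Bbbk$-space $\bar Y$ with three bases $f^x$ and three flags. The minor vanishes in $\Bbbk$ and the leading coefficients do not. This means that the $i$-dimensional member $\bar Y^0$ of the flag at $0$ is not complementary to the $(n-i)$-dimensional member $\bar Y^\infty$ of the flag at $\infty$.

\smallskip
{\it Step 3: a vector bundle.} Write ${\sf d}=d/du$, and let ${\cal D}={\sf d}^n+\sum a_k{\sf d}^k$ be the operator with kernel $Y$. It is Fuchsian. The $a_k$ have bounded degree and norm $\lesssim1$. They have at most simple poles at the $-z_j$, where ${\rm res}\,a_{n-1}=-1$. So ${\cal D}$ reduces to an operator over $\Bbbk(u)$ with the same exponents. Let ${\cal E}$ be the sheaf on ${\mathbb P}^1_\Bbbk$ of operators $\sum_{k<n}c_k{\sf d}^k$ such that
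\begin{itemize}
\item $c_k$ vanishes to order $k$ at $0$ and $-1$, and is $O(u^k)$ at $\infty$,
\item at $-z_j$ the polar part of $(c_k)_k$ is a constant multiple of that of $(a_k)_k$,
\item $c_k$ is regular elsewhere.
\end{itemize}
This is a bundle of rank $n$ and degree $\sfb-s$. It lies between $\bigoplus{\cal O}(-k)$ and $\bigoplus{\cal O}(\sfb-k)$.

Left multiplication by ${\sf d}$ modulo ${\cal D}$ defines a connection on ${\cal E}$. It is regular at $-z_j$: before reduction the stalk there is $Y^*\otimes{\cal O}$, and regularity is a polynomial condition on the $a_k$. At $0,-1,\infty$ it is logarithmic, and the residues have eigenvalues $l(\mu)$, $l(\lambda)$, $-l(\kappa)$. A horizontal subbundle of rank $r$ therefore has degree $\sum_Il(\kappa)-\sum_{I'}l(\mu)-\sum_{I''}l(\lambda)$ for some subsets of cardinality $r$.

Write ${\cal E}=\bigoplus{\cal O}(e_r)$ with $\sfb\ge e_1\ge\dots\ge e_n\ge-n$. The sheaf of logarithmic differentials has degree $1$. If $e_r-e_{r+1}\ge2$, the first $r$ summands would thus be horizontal, and the triple would be resonant. So all gaps are $\le1$. Since $\sfb=2n^2$ we get $e_n\ge0$, and hence
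$$
\dim H^0({\cal E})=\sfb-s+n.\leqno(1)
$$

{\it Step 4: too many sections.} For $\gamma$ of size $N^{O(1)}$ put $\partial=\sum\gamma_j\partial_j$. Let $\varphi^x:Y\to K_Y[u]$ be the linear map with $f^x_a\mapsto\partial f^x_a$. It does not lower orders at $x$. We have $\varphi^x=\partial-\nabla^x$, where $\nabla^x$ differentiates the coordinates with respect to $f^x$. So the differences $\varphi^x-\varphi^{x'}$ induce endomorphisms of $\bar Y$. Consider the linear system
$$
\varphi^0-\varphi^x+B_0-B_x=0\qquad(x=-1,\infty)
$$
over $\Bbbk$. Its unknowns are $\gamma\in\Bbbk^\sfb$ and endomorphisms $B_x$ of $\bar Y$ preserving the flag at $x$. There are $\sfb+3(n+s)$ unknowns and $2n^2$ equations.

One equation is redundant. By Step 2 there are a non-zero $y\in\bar Y^0\cap\bar Y^\infty$ and a non-zero functional $\ell$ killing $\bar Y^0+\bar Y^\infty$, and then $\ell(\nabla^xy)=\ell(B_xy)=0$ for $x=0,\infty$. So the space of solutions has dimension greater than $\sfb-s+n$. We embed it into $H^0({\cal E})$, which contradicts (1).

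Lift a solution and put $\varphi=\varphi^0+B_0$. By Cramer's rule, $w\,\varphi(f)=\sum_{k<n}P_kf^{(k)}$ for $f\in Y$, where the polynomials $P_k$ are linear in $\varphi$ and have norm $\lesssim\|\varphi\|$. For each $x$, the map $\varphi$ differs negligibly from one which does not lower orders at $x$. Hence, in each case up to a negligible polynomial, $P_k$ is divisible by $u^{|\mu|+k}$, is divisible by $(u+1)^{|\lambda|+k}$, and has degree $\le|\kappa|+k$. The two divisors are monic and coprime over $\ZZ$. Division with remainder therefore gives
$$
P_k=u^{|\mu|+k}(u+1)^{|\lambda|+k}q_k+(\mbox{negligible}),\qquad\deg q_k\le\sfb-k.
$$
The functionals $f\mapsto f^{(k)}(-z_j)$, $k<n$, have rank $n-1$. Both $(P_k(-z_j))_k$ and $({\rm res}\,a_k)_k$ are relations between them, so these vectors are proportional. Thus $c_k=(u^2+u)^kq_k/\prod(u+z_j)$ defines a section of ${\cal E}$, which depends linearly on the solution.

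If this section vanishes, then $\varphi$ is negligible. So $\partial w/w=\sum\gamma_j/(u+z_j)$ is negligibly close to a constant. This forces $\gamma=0$ in $\Bbbk^\sfb$, and then all $B_x$ vanish. \hfill$\Box$

\bigskip
{\bf (4.2) The trace form. } For $L$-dominant $\kappa,\mu$ of size $O(N)$ put
$$
H(\kappa,\mu)=\Hom_L(V^L_\kappa\otimes(V^L_\mu)^*,V).
$$
Its dimension is at most a weight multiplicity of $V$, so it is $O(N^{s-n+1})$. The contravariant forms induce the trace form $(\Phi,\Phi')={\rm tr}(\Phi^\dagger\Phi')$ on it.

For an integer $m$, let $H_m(\kappa,\mu)$ be the subspace which in (1.4), equation (2), is defined by the additional condition $\varepsilon_i\le\mu(i)+m$. It is zero unless $\kappa+m\omega$ and $\mu+m\omega$ are $G$-dominant. In that case restriction identifies $\Hom_G(V_{\kappa+m\omega}\otimes V^*_{\mu+m\omega},V)$ with it. By (1.2) d), all these identifications preserve norms up to $N^{O(1)}$.

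\medskip
{\bf Proposition. } {\it Assume that $(\kappa+m\omega,\mu+m\omega,\lambda)$ is not resonant. Then the map $H_m(\kappa,\mu)\to H_{m+\sfb}(\kappa,\mu)^*$ given by the trace form is injective. The valuations of its elementary divisors have sum $O(N^{s-n+1}\log N)$.}

\medskip
{\it Proof. } We may assume that $m=0$ and that $\kappa,\mu$ are dominant. Let $E=E_1\oplus E_2$ be the standard representation, decomposed under $L$. Put $W=E^{\otimes\sfb}\otimes\det^{-\sfb/n}$ and $\tilde H=\Hom_G(V_\kappa\otimes V_\mu^*,V\otimes W)$. Let $\hat z$ act on the $j$-th factor of $W$ by $1$ on $E_1$ and by $z_j$ on $E_2$. On $\tilde H$ consider the form
$$
Q(\Phi,\Phi')=(\hat z\,{\rm res}\,\Phi,\ {\rm res}\,\Phi'),
$$
where res is restriction to $V^L_\kappa\otimes(V^L_\mu)^*$. It has norm $\lesssim1$. We claim that in an orthonormal basis
$$
|\det Q|\ge N^{-O(\dim\tilde H)}.\leqno(2)
$$
This implies the Proposition. Indeed, let $w_0\in W$ be $G$-invariant of norm $1$. For $\Phi\in H_0$ we have $Q(\Phi\otimes w_0,\Phi')=(\Phi,\Phi'')$, where $\Phi''$ is the contraction of ${\rm res}\,\Phi'$ with $\hat zw_0$. Since $X_i^{\sfb+1}W=0$, the map $\Phi''$ lies in $H_\sfb$, and $\|\Phi''\|\lesssim\|\Phi'\|$. By (2), the restriction of $Q:\tilde H\to\tilde H^*$ to $H_0\otimes w_0$ has the asserted properties, and it factors through $H_\sfb^*$.

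To prove (2), twist by powers of the determinant so that $\kappa,\mu,\lambda$ are partitions and $\tilde H=\Hom_G(V_\kappa,V_\mu\otimes V_\lambda\otimes E^{\otimes\sfb})$. The triple remains non-resonant in the sense of (4.1). Embed $V_\mu$ and $V_\lambda$ into tensor powers of $E$. Attach the parameter $\zeta_j=0$ to the $|\mu|$ factors of the first, the parameter $1$ to the $|\lambda|$ factors of the second, and $z_1,\dots,z_\sfb$ to the remaining factors. For a partition $\varrho$ put
$$
\beta_\varrho=\sum_{|S|=|\varrho|}{\rm pr}^S_\varrho\prod_{j\notin S}\zeta_j,
$$
where ${\rm pr}^S_\varrho$ projects $E^{\otimes S}$ to its $V_\varrho$-isotypic part. These operators act on $\tilde H$. We show that
$$
Q(\Phi,\Phi')=\frac{\dim V^L_{\mu'}}{\dim V_{\mu'}}\ {\rm tr}(\Phi'^\dagger\beta_{\mu'}\Phi).\leqno(3)
$$
The left side is a sum over the sets $S$ of $|\mu'|-|\mu|$ factors outside $V_\mu$. The term of $S$ is $\prod_{S^c}\zeta_j$ times the pairing of the components in $E_1^{\otimes S}\otimes E_2^{\otimes S^c}$, where $S^c$ consists of the other factors outside $V_\mu$. Regard $\Phi$ and $\Phi'$ as maps $V_\kappa\otimes(E^*)^{\otimes S^c}\to V_\mu\otimes E^{\otimes S}$. This pairing is then the trace of $\Phi'^\dagger\Phi$ on the part of top $\omega$-degree, and source and target have the same top degree. A constituent $V_\varrho$ which meets the top part of the source begins with $\kappa_1,\dots,\kappa_i$. One which meets the top part of the target ends with $\mu_{i+1},\dots,\mu_n$. So only $\varrho=\mu'$ contributes, and (3) follows from Schur's lemma.

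The $\beta_\varrho$ are the operators of [K-P], divided by the hook product of $\varrho$. By [K-P], Theorem 1.3, they commute, and each system of eigenvalues belongs to a space $Y$ of polynomials with degrees $l(\kappa)$ and Wronskian $\prod(u+\zeta_j)$. In our normalization the eigenvalue of $\beta_\varrho$ is the Vandermonde determinant of $l(\varrho)$ times the minor with columns $l(\varrho)$, computed in a basis of $Y$ with monic Wronskian. Translating the $\zeta_j$ translates $Y$.

On $\tilde H$ we have $\beta_\varrho=0$ unless $\varrho\supseteq\mu$, so $Y$ has orders $l(\mu)$ at $0$. In the same way it has orders $l(\lambda)$ at $-1$. Its field of definition has degree at most $\dim\tilde H$ over $\QQ(z)$. By (4.1), all eigenvalues of $\beta_{\mu'}$ are therefore $\gtrsim1$. By (1.2), the form ${\rm tr}(\Phi'^\dagger\Phi)$ on $\tilde H$ has an inverse of norm $\lesssim1$. So (3) implies (2). \hfill$\Box$

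\section{Truncation at the midpoint of an edge}

Put $\tau=N^{3/4}$ and ${\sf q}={\sf f}_G/{\sf f}_L$. The module $\OO/p^a$ has length $a$. We do not distinguish between a lattice and the closed unit ball of its gauge norm.

\bigskip
{\bf (5.1) Integrable Frobenius vectors. } Write $e=v_\kappa\otimes v_\mu^*$. Call an $L$-equivariant map $\Phi:V^L_\kappa\otimes(V^L_\mu)^*\otimes W\to V$ {\it $\delta$-integrable} if
$$
X_j^m\,\Phi(e\otimes W)=0\quad\mbox{for all }j<n\mbox{ and all }m\ge0\mbox{ with }m>\mu(j)+\delta.
$$
The restriction of a $G$-equivariant map is $O(\deg W)$-integrable. A tensor $\bt$ has {\it depth} $\le l$ if it is a combination of vectors obtained from $e$ by applying at most $l$ root vectors of $L$ to the two factors. By induction on $l$, the space $\bt\otimes W$ then lies in $U_{\le l}({\rm Lie}\,L)(e\otimes W)$. Since $({\rm ad}\,X_j)^3=0$, a $\delta$-integrable $\Phi$ satisfies
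$$
X_j^m\,\Phi(\bt\otimes W)=0\qquad(m\ge0,\ m>\mu(j)+\delta+2l).\leqno(1)
$$
Let $\XX_\delta\subset V^\circ$ be the $\OO$-span of the Frobenius vectors for $L$ of width $\delta$ whose map $\Phi$ is $\delta$-integrable. It is graded by the $\omega$-degree. Below, $\delta\ge2\tau$ is a fixed multiple of $\tau$. Let $u_1\le\dots\le u_D$ be the valuations of the elementary divisors of $\XX_\delta+p^{2\tau}V^\circ$ in $V^\circ$.

\bigskip
{\bf (5.2) Lemma. } {\it At most $D/{\sf q}+O(N^{-1/8}D)$ of the $u_j$ are smaller than $2\tau$.}

\medskip
{\it Proof. } Let $r$ be their number. There are generators $v_1,\dots,v_r$ of $\XX_\delta$ with $\|v_1\wedge\dots\wedge v_r\|\ge p^{-2\tau r}$. Fix a small, strictly dominant $\eta$. On the span of the $v_j$ let $x$ be the norm for which they are orthogonal of length $p^{\la\nu_j,\eta\ra}$. By (2.4) a) and (3.1), the norm $[\ ]_\eta$ for the group $L$ is at most $p^{O(\tau)}x$, and its volume relative to $x$ is $O(r\tau)$.

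Put $\tau'=N^{7/8}$ and apply (2.3) with $L'$ the torus. The terms $e_{\mu-l}r_l$ have depth $O(\tau')$. By (1) their images lie in the span of $B_{C\tau'}$. Consider the subspace on which the $B_{C\tau'}$-coordinates of the ${\sf f}_L$ vectors $kv$ vanish. On it we have $[\ ]_\eta\le p^{-\tau'}x$, so its dimension is $O(r\tau/\tau')$. Hence $r\le{\sf f}_L\,\#B_{C\tau'}+O(N^{-1/8}D)$, and we conclude by (1.4). \hfill$\Box$

\bigskip
{\bf (5.3) The truncated lattice. } Let $k_1,\dots,k_{\sf q}$ be any representatives of $P\backslash K$, where $P=K\cap p^\omega Kp^{-\omega}$. The map $v\mapsto(p^{-\omega/2}k_av)_a$ embeds $V$, with the norm $[\ ]_{\omega/2}$ for the group $G$, isometrically into $V^{\sf q}$. Let ${\cal S}$ be the image of the unit ball. For submodules of $(V^\circ)^{\sf q}$ write $A\sim A'$ if their images modulo $p^\tau$ differ by length $O(N^{-\epsilon}\tau D)$; that is, if the sum of the images has such a length over their intersection.

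\medskip
{\bf Proposition. } {\it If $\delta/\tau$ is a large enough constant, then ${\cal S}\sim\XX_\delta^{\sf q}$.}

\medskip
{\it Proof. } Apply (2.3), for the group $G$ and $\eta=t_0\omega$, to the basis $v_j$ of (3.2). Each term $\theta_L^{\mu-l}r_l$ gives a Frobenius vector for $L$ whose map is restricted from $G$. Hence each map $p^{-t_0\omega}k_a$ has norm $\lesssim1$ from $\flat_{t_0\omega}$ to the gauge norm of $\XX_\delta+p^{2\tau}V^\circ$. By definition, each map $p^{-\omega}k_a$ has norm $\le1$ from $[\ ]_\omega$ to $\|\ \|$.

Interpolate at the parameter $t\le\frac12$ with $(1-t)t_0+t=\frac12$. We may use a homogeneous basis of $V^\circ$ adapted to $\XX_\delta+p^{2\tau}V^\circ$. Let ${\cal Y}\supseteq\XX_\delta$ be the lattice with exponents $u_j/2$ in this basis. Let $y$ be the point with parameter $t$ on the geodesic from $\flat_{t_0\omega}$ to $[\ ]_\omega$. We find that the ball of radius $N^{-C}$ for $y$ is mapped onto a lattice ${\cal S}_1\subset{\cal S}\cap{\cal Y}^{\sf q}$. By the volume estimates in (3.2) and (3.3), ${\cal S}/{\cal S}_1$ has length $O(DN^{1/2}\log N)$.

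The module ${\cal S}$ is saturated of rank $D$. Taking $D$-th exterior powers in ${\cal S}_1\subset{\cal Y}^{\sf q}$ therefore gives $\sum_{j\le D/{\sf q}}u_j=O(DN^{1/2}\log N)$. Together with (5.2), this shows that the images of ${\cal S}$, ${\cal S}_1$, ${\cal Y}^{\sf q}$ and $\XX_\delta^{\sf q}$ modulo $p^\tau$ all have length $\tau D(1+O(N^{-\epsilon}))$. The claim follows from ${\cal S}\supset{\cal S}_1\subset{\cal Y}^{\sf q}\supset\XX_\delta^{\sf q}$. \hfill$\Box$

\bigskip
{\bf (5.4) Proposition. } {\it If $\delta'/\delta$ is a large enough constant, the image of
$$
{\cal R}=\{v\in\XX_\delta:\ \la v,\XX_{\delta'}\ra\subset p^\tau\OO\}
$$
in $V^\circ/p^\tau$ has length $O(N^{-\epsilon}\tau D)$.}

\medskip
{\it Proof. } Decompose each $V^L_{p\mu}\otimes W_0$ as in (1.2) c), with projections $\pi$ onto modules $V^L_\kappa$. Call $\bt=(\pi\otimes1)(\theta_L^\mu\otimes w)$ a test tensor of type $(\kappa,\mu)$, where $w$ runs over an orthonormal basis of $W_0$. We have $\kappa=p\mu+O(\log N)$. We keep only the types with $H(\kappa,\mu)\ne0$; for these, $\kappa-\mu$ is a weight of $V$. There are $N^{n-1}(\log N)^{O(1)}$ test tensors. Define
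$$
\Psi_\bt(v)={\rm Av}(v\otimes\la\bt,\cdot\,\ra)\in H(\kappa,\mu),\qquad\mbox{so that}\qquad(\Psi_\bt(v),\Phi')=\la v,\Phi'(\bt)\ra.
$$
By (1.2) and (2.4) d), $\max_\bt\|\Psi_\bt(v)\|$ agrees with $\|v\|$ up to $N^{O(1)}$. We claim that there is an integer $m=O(\delta)$ such that
$$
\Psi_\bt(v)\mbox{ has distance }\lesssim p^{-\tau}\mbox{ from }H_m(\kappa,\mu)\qquad\mbox{for all }\bt\mbox{ and all }v\in\XX_\delta.\leqno(2)
$$
It suffices to treat a generator $v=\Phi(\theta^{\mu'}\otimes w')$. Then $\Psi_\bt(v)(e)=\Phi(Z)$, where
$$
Z=\int\la\check g\bt,e\ra\;g(\theta^{\mu'}\otimes w')\ \in A_{\mu'}\otimes W'.
$$
This vector has weight $\kappa-\mu$. By (2.4) c) it has norm $\le p^{-\tau}$ unless $\mu'=\mu+O(\delta)$. By (2.5), up to an error $p^{-\tau}$, its weights in the first factor are $p\mu+O(\delta)$. Its weights in the second factor are then $-\mu+O(\delta)$. So $Z$ has depth $O(\delta)$ up to this error. Now (1) and the compatibility of $B$ with the kernels of the $X_j^m$ give (2).

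Let $\Phi'\in H_{m+\sfb}(\kappa,\mu)$. By (1), the map $\Phi'\circ(\pi\otimes1)$ is $\delta'$-integrable. Hence $|(\Psi_\bt(v),\Phi')|\lesssim p^{-\tau}\|\Phi'\|$ for $v\in{\cal R}$. Suppose that $(\kappa+m\omega,\mu+m\omega,\lambda)$ is not resonant. Then (2) and (4.2) show that $\Psi_\bt({\cal R})$ has length $O(N^{s-n+1}\log N)$ modulo $p^\tau$.

The linear forms $p\sum_I\mu_j-\sum_{I'}\mu_j$ are not multiples of $\sum\mu_j$. So only $N^{n-2}(\log N)^{O(1)}$ test tensors are resonant, and each of them contributes a length $O(\tau N^{s-n+1})$. The total length is at most $N^s(\log N)^{O(1)}$. \hfill$\Box$

\section{The Hecke operators on automorphic forms}

{\bf (6.1) Automorphic forms. } We return to the setting of (0.2). The group $U$ acts on $V$ through $U_{\mathfrak p}=K$, and on $\Lambda$ through the other places above $p$. We give $\Lambda$ a $U$-invariant norm. Then
$$
M=\{f:{\bf G}(F^+)\backslash{\bf G}({\mathbb A}^\infty)\to V\otimes\Lambda\ :\ f(gu)=u^{-1}f(g)\mbox{ for }u\in U\}.
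$$
Put $d=\dim M$. Evaluation at representatives $g_x$ of the double cosets identifies $M$ with a sum of copies of $V\otimes\Lambda$. So every norm on $V$ defines a norm on $M$, for which we keep the same name. Put
$$
(T_if)(g)=\sum_{h\in Kp^{-\omega_i}K/K}h\,f(gh)\qquad(1\le i\le n).
$$
The twist $f\mapsto g_pf(g)$ identifies $M$ with a space of classical automorphic forms, and $T_i$ with the usual double coset operator. So the $T_i$ are simultaneously diagonalizable. The eigenvalue of $T_i$ is $p^{i(n-i)/2}$ times the $i$-th elementary symmetric function of the inverses of the Satake parameters.

Define $M'$ like $M$, with $\Lambda^*$ in place of $\Lambda$ and with $k\in K$ acting on $V$ by $\check k$. It is dual to $M$ under $\la f,f'\ra=\sum_x\la f(g_x),f'(g_x)\ra$. Fix $i<n$ and put $\omega=\omega_i$. Writing $h=kp^{-\omega}$ we obtain
$$
\la T_if,f'\ra=\sum_e\big\la\,(p^{-\omega/2}k_e\otimes\iota_e)\,f(g_{y(e)}),\ p^{-\omega/2}k'_e\,f'(g_{x(e)})\,\big\ra.\leqno(1)
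$$
Here $e$ runs over the double cosets of level $K\cap p^{-\omega}Kp^\omega$ at ${\mathfrak p}$, the $k_e,k'_e$ lie in $K$, and the $\iota_e$ are isometries of $\Lambda$. Since $U$ acts freely, the $k_e$ with a given $y(e)$ represent $P\backslash K$, and so do the $k'_e$ with a given $x(e)$. In the notation of (3.4), it is immediate that
$$
T_i:(M,x_1)\to(M,x_0)\quad\mbox{and}\quad T_i:(M,x_0)\to(M,x_{-1})\quad\mbox{have norm}\le1.\leqno(2)
$$

\medskip
{\bf (6.2) Proposition. } {\it The map $T_i:(M,[\ ]_{\omega/2})\to(M,[\ ]_{\omega/2}^\vee)$ has norm $\le1$. All but $O(N^{-\epsilon}d)$ of its elementary divisors have valuation $<\tau$.}

\medskip
{\it Proof. } By (1), the form $\la T_if,f'\ra$ on the two unit balls is the restriction of the standard pairing between $\bigoplus_eV^\circ\otimes\Lambda^\circ$ and $\bigoplus_eV^\circ\otimes(\Lambda^*)^\circ$. For submodules $A,A'$ of these, let $\ell(A,A')$ be the length of the image of $A$ in $\Hom(A',\OO/p^\tau)$. If $A$ or $A'$ is changed modulo $p^\tau$ by some length, then $\ell(A,A')$ changes by at most that length.

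By (5.3) we may replace the two unit balls by $\bigoplus_e\XX_\delta\otimes\Lambda^\circ$ and $\bigoplus_e\XX_{\delta'}\otimes(\Lambda^*)^\circ$, at the cost of $O(N^{-\epsilon}\tau d)$. By (5.4) we then get $\ell=\tau d(1+O(N^{-\epsilon}))$. This is the claim. \hfill$\Box$

\bigskip
{\bf (6.3) Separating eigenforms. } Let $\Sigma$ be the set of places of $F$ which are split over $F^+$ and prime to $p$, and at which $U$ is hyperspecial. For a squarefree product ${\mathfrak a}$ of places in $\Sigma$, let $T_{\mathfrak a}$ be the product of the first Hecke operators at these places. The $T_{\mathfrak a}$ preserve the unit ball $M^\circ$ of $x_0$.

Consider the systems of Hecke eigenvalues in $M$ at $\Sigma$ and ${\mathfrak p}$. Let ${\cal F}$ be the set of those which come from a regular algebraic, conjugate self-dual cuspidal representation $\Pi$ of ${\rm GL}_n({\mathbb A}_F)$ of conductor $\le C$ and weights $\le CN$, where $C$ is a large constant. Let $M^c$ be the sum of the corresponding eigenspaces.

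\medskip
{\bf Lemma. } {\it 1.) $M^c$ has codimension $o(d)$ in $M$.

2.) The vectors of eigenvalues of the $T_{\mathfrak a}$ with ${\rm Nm}\,{\mathfrak a}\le N^{O(1)}$, attached to the elements of ${\cal F}$, are linearly independent.}

\medskip
{\it Proof. } 1.) By [La], Corollaire 5.3 (cf. [Gu], Theorem 2.2), each representation occurring in $M$ has a base change $\Pi_1\boxplus\dots\boxplus\Pi_r$ with discrete conjugate self-dual $\Pi_j$. It is compatible with local base change at the infinite, the split and the unramified inert places. So the conductors are bounded. If $r=1$, then $\Pi_1$ is cuspidal because $\lambda$ is regular.

Let $r>1$. The central character of each $\Pi_j$ has bounded conductor and one of $O(1)$ infinity types, so it lies in a set of $O(1)$ characters. Fix $w\in\Sigma$. The Satake parameters $\alpha_j$ at $w$ then satisfy one of $O(1)$ equations $(\prod_I\alpha_j)^n=c'(\prod\alpha_j)^{|I|}$, with $0<|I|<n$ and $|c'|=1$.

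On the other hand, these parameters, taken modulo scalars, become equidistributed for the Plancherel measure (cf. [Sh]). Indeed, for a Hecke operator at $w$ supported on elements of unit determinant, the trace formula is a finite sum over elements $\gamma$ of which only $1$ is central. By Weyl's formula, ${\rm tr}(\gamma|V)/D\to0$ for non-central $\gamma$. Our equations define a compact family of closed null sets, and 1.) follows.

2.) Let $a_\Pi({\mathfrak a})$ be the unitarily normalized eigenvalues. The $\Pi$ are tempered by [Ca]. Hence $\sum a_\Pi({\mathfrak a})\overline{a_{\Pi'}({\mathfrak a})}\,{\rm Nm}\,{\mathfrak a}^{-z}$ is $L(z,\Pi\times\tilde\Pi')$ times an Euler product which is bounded for ${\rm Re}\,z\ge\frac34$. For $\Pi=\Pi'$ this product is bounded below at $z=1$.

The analytic conductors are $N^{O(1)}$. The $L$-function has a pole only for $\Pi=\Pi'$. Its residue is then $\gtrsim1$ by [Br], Theorem 3, and it grows polynomially in the conductor by [Br], section 1. Mellin inversion gives
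$$
\sum_{\mathfrak a}a_\Pi({\mathfrak a})\overline{a_{\Pi'}({\mathfrak a})}\,\phi({\rm Nm}\,{\mathfrak a}/X)=\delta_{\Pi,\Pi'}\,r_\Pi X+O(N^{O(1)}X^{3/4}),\qquad r_\Pi\gtrsim1,
$$
for a fixed bump function $\phi\ge0$. Since $\#{\cal F}\le N^{O(1)}$, this matrix is invertible when $X$ is a large power of $N$. \hfill$\Box$

\bigskip
{\bf (6.4) Proposition. } {\it The lattice $M^c\cap M^\circ$ has colength $O(dN\log N)$ in the direct sum of its projections to the eigenspaces.}

\medskip
{\it Proof. } The classical model of $M$ is defined over the Galois closure $F'$ of $F$. Let ${\rm Nm}\,{\mathfrak a}\le N^{O(1)}$. The matrix of $T_{\mathfrak a}$ consists of sums of matrix coefficients of $V\otimes\Lambda$ at elements of ${\bf G}(F^+)$. These elements and their inverses have denominators dividing a fixed multiple of ${\rm Nm}\,{\mathfrak a}$. So the eigenvalues of $T_{\mathfrak a}$ have a common denominator of size $N^{O(N)}$. All their complex conjugates are $\le N^{O(1)}$, since ${\bf G}$ is totally definite.

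Let $m_\Pi$ be the dimension of an eigenspace and let $e_\Pi$ be the projection to it. The set ${\cal F}_j=\{\Pi:m_\Pi\ge j\}$ is stable under ${\rm Gal}(\bar\QQ/F')$ by [Cl], Th\'eor\`eme 3.13. By (6.3) there is a set ${\cal I}_j$ of $\#{\cal F}_j$ ideals such that the eigenvalues of the $T_{\mathfrak a}$, ${\mathfrak a}\in{\cal I}_j$, on ${\cal F}_j$ have a determinant ${\sf D}_j\ne0$. Its square lies in $F'$. The product formula gives $v_p({\sf D}_j)=O(\#{\cal F}_j\,N\log N)$.

Choose generic elements $f_1,f_2,\dots$ of $M^c\cap M^\circ$. Then the $e_\Pi f_j$ with $j\le m_\Pi$ form a basis of the direct sum of the projections. In this basis the vectors $T_{\mathfrak a}f_j$, ${\mathfrak a}\in{\cal I}_j$, have a block triangular matrix with determinant $\prod_j{\sf D}_j$. These vectors lie in $M^c\cap M^\circ$, and $\sum_j\#{\cal F}_j\le d$. \hfill$\Box$

\section{Distribution of slopes}

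For an eigenform $f$ let $\sigma_i(f)$ be $\log_p$ of the absolute value of its $T_i$-eigenvalue.

\bigskip
{\bf (7.1) Proposition. } {\it For each $i$, the numbers $\sigma_i(f)/N$ become equidistributed with respect to the image of ${\sf m}$ under $\la\ \cdot\ ,\omega_i\ra$.}

\medskip
{\it Proof. } For $i=n$ this holds because $\sigma_n(f)=\la\lambda,\omega_n\ra$. Let $i<n$, and let $n_r$ be the sum of the $r$ largest $\sigma_i(f)$. By (6.1) we have $n_r\le h_r(x_1)$. In view of (3.3), it suffices to prove that $n_r\ge h_r(x_1)-o(Nd)$ for $r\le(1-o(1))d$.

In (6.2) replace the elementary divisors of valuation $\ge\tau$ by $1$. We obtain an invertible operator $T'$ which agrees with $T_i$ on a subspace of codimension $O(N^{-\epsilon}d)$. By (3.3) it satisfies
$$
\log_p|\det T'|=2\,\vol[\ ]_{\omega_i/2}+O(\tau d)=\vol\,x_1+O(\tau d).
$$
Put $y_m(f)=\|T'^mf\|$. Equation (2) of (6.1) and the criterion of (1.3) give $y_{\pm1}\approx x_{\pm1}$. The operator $T'$ acts by an isometry on the space of norms. So by (3.4), each $y_m$ lies within $O(N^{-\epsilon})$ of the midpoint of $y_{m-1}$ and $y_{m+1}$. By the convexity of $h_r$, the second differences of $m\mapsto h_r(y_m)$ are at least $-O(N^{1-\epsilon}d)$. Hence
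$$
h_r(y_m)\ge m\,h_r(x_1)-O(m^2N^{1-\epsilon}d).
$$
Take $m=\lceil\log^2N\rceil$. By (6.3), the operators $T_i^m$ and $T'^m$ agree on a subspace of $M^c$ which has codimension $o(d)$ in $M$. The elementary divisors of $T'^m$ have valuations $O(mN)$. By interlacing, $\bigwedge^rT_i^m$ has norm at least $p^{m\,h_r(x_1)-o(mNd)}$ on $M^c$. By (6.4) this norm is at most $p^{m\,n_r+O(dN\log N)}$. Dividing the exponents by $m$ gives the claim. \hfill$\Box$

\bigskip
{\bf (7.2) The joint distribution. }

\medskip
{\bf Theorem. } {\it The vectors ${\bf s}(f)/N$ become equidistributed with respect to ${\sf m}$.}

\medskip
{\it Proof. } Let $M_1$ be spanned by the eigenforms with $\sigma_i(f)\ge-CN$ for all $i$. By (7.1) it has codimension $o(d)$. For such a form define $\sigma(f)\in\RR^n$ by $\la\sigma(f),\omega_i\ra=\sigma_i(f)$. Let $S\subset M_1$ be spanned by some of the eigenforms. Let $\sigma(S)$ be the sum of their $\sigma(f)$, and let $\vol_S$ denote the volume of a norm restricted to $S$.

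Fix $i<n$. On $M_1$ the norm $\|T_if\|$ is at most $x_1$, and by (7.1) the two norms have the same volume up to $o(Nd)$. The same is then true on $S$. Together with the second inequality in (6.1), equation (2), this gives $\vol_S(x_{\pm1})\le\pm\la\sigma(S),\omega_i\ra+o(Nd)$. By convexity along $\gamma_\pm$ and (3.4), the convex function
$$
\eta\mapsto\vol_S(\flat_\eta)-\la\sigma(S),\eta\ra
$$
is $\le o(Nd)$ at $\pm t_0\omega_i$. By (3.2) this also holds for $i=n$, and the value at $0$ is $o(Nd)$. Hence the function is $o(Nd)$ on the convex hull of these $2n$ points, which is a neighbourhood of $0$.

Fix $\eta$ in this neighbourhood. Let $S$ be spanned by the $r$ forms with the largest $\la\sigma(f),\eta\ra$. We obtain
$$
\la\sigma(S),\eta\ra\le h_r(\flat_\eta)+o(Nd),
$$
with equality for $S=M_1$. Let ${\sf m}'$ be a limit distribution of the $\sigma(f)/N$ along a subsequence. By (3.3) we have shown that the image of ${\sf m}'$ under $\la\ \cdot\ ,\eta\ra$ is dominated by that of ${\sf m}$ in the convex order. By homogeneity this holds for every $\eta\in\RR^n$.

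In particular, the quadratic form $\eta\mapsto\int\la\nu,\eta\ra^2\,d({\sf m}-{\sf m}')$ is positive semidefinite. By (7.1) it vanishes on the basis $\omega_1,\dots,\omega_n$, so it is zero. Two measures on $\RR$ which are comparable in the convex order and have the same second moment are equal. Hence ${\sf m}'={\sf m}$ by the Cram\'er--Wold theorem.

The walls of the dominant cone are null sets for ${\sf m}$. So $\sigma(f)$ is strictly dominant for all but $o(d)$ forms. For these, the Newton polygon of the Hecke polynomial shows that ${\bf s}(f)=\sigma(f)+\rho$. \hfill$\Box$

\bigskip
{\bf (7.3) Proof of the Corollary. } The measure ${\sf m}$ is absolutely continuous on the hyperplane $\sum\nu_j=\sum\lambda_{\infty,j}$. So the first assertion follows from the Theorem. For small $\gamma$, the inequality $\la\lambda_\infty-\nu(a),\xi\ra\le\gamma$ cuts out of ${\cal P}_{\lambda_\infty}$ the simplex
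$$
a_{rj}\ge0\quad(r<j),\qquad\sum_{r<j}a_{rj}(\xi_r-\xi_j)\le\gamma.
$$
This simplex lies in ${\cal P}_{\lambda_\infty,p}$, and its volume is $\gamma^s/(s!\prod(\xi_r-\xi_j))$. By (1.4), the volume of ${\cal P}_{\lambda_\infty,p}$ is asymptotic to $D/({\sf f}_GN^s)$. Since ${\sf f}_G\,d=h_{\rm Iw}\,D\dim\Lambda$, the asymptotic formula follows.

The support of ${\sf m}$ consists of the $\nu$ for which $((p-1)\lambda_\infty,\nu,p\nu)$ lies in the Littlewood--Richardson cone. This is the cone of spectra of Hermitian triples $(A,B,A+B)$ (cf. [F]), which gives the second part. \hfill$\Box$

\bigskip\bigskip
{\Large\bf References}

\medskip
[AST] Asherova, R., Smirnov, Yu., Tolstoy, V., Description of a class of projection operators for semisimple complex Lie algebras, Math. Notes {\bf 26} (1979)

[B-E] Boucksom, S., Eriksson, D., Spaces of norms, determinant of cohomology and Fekete points in non-Archimedean geometry, Adv. Math. {\bf 378} (2021)

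[Br] Brumley, F., Effective multiplicity one on ${\rm GL}_n$ and narrow zero-free regions for Rankin--Selberg $L$-functions, Amer. J. Math. {\bf 128} (2006)

[Bu] Buzzard, K., Families of modular forms, J. Th\'eor. Nombres Bordeaux {\bf 13} (2001)

[Ca] Caraiani, A., Local-global compatibility and the action of monodromy on nearby cycles, Duke Math. J. {\bf 161} (2012)

[Cl] Clozel, L., Motifs et formes automorphes, in: Automorphic forms, Shimura varieties and $L$-functions I, Academic Press 1990

[D-K] Duke, W., Kowalski, E., A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations, Invent. Math. {\bf 139} (2000)

[D-R] Dwork, B., Robba, P., Effective $p$-adic bounds for solutions of homogeneous linear differential equations, Trans. AMS {\bf 259} (1980)

[F] Fulton, W., Eigenvalues, invariant factors, highest weights, and Schubert calculus, Bull. AMS {\bf 37} (2000)

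[G] Gouv\^ea, F., Where the slopes are, J. Ramanujan Math. Soc. {\bf 16} (2001)

[G-M] Gouv\^ea, F., Mazur, B., Families of modular eigenforms, Math. Comp. {\bf 58} (1992)

[Gu] Guerberoff, L., Modularity lifting theorems for Galois representations of unitary type, arXiv:0906.4189

[K] Kashiwara, M., Global crystal bases of quantum groups, Duke Math. J. {\bf 69} (1993)

[K-P] Karp, S., Purbhoo, K., Universal Pl\"ucker coordinates for the Wronski map and positivity in real Schubert calculus, arXiv:2309.04645

[La] Labesse, J.-P., Changement de base CM et s\'eries discr\`etes, in: On the stabilization of the trace formula, International Press 2011

[Lo] Loeffler, D., Explicit calculations of automorphic forms for definite unitary groups, arXiv:0801.3176

[LTXZ] Liu, R., Truong, N., Xiao, L., Zhao, B., Slopes of modular forms and geometry of eigencurves, arXiv:2302.07697

[M1] Mahnkopf, J., On truncation of irreducible representations of Chevalley groups, arXiv, July 2011

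[M2] Mahnkopf, J., On truncation of irreducible representations of Chevalley groups II, arXiv:1312.1917

[MTV] Mukhin, E., Tarasov, V., Varchenko, A., Schubert calculus and representations of the general linear group, J. AMS {\bf 22} (2009)

[PRV] Parthasarathy, K., Ranga Rao, R., Varadarajan, V., Representations of complex semi-simple Lie groups and Lie algebras, Ann. of Math. {\bf 85} (1967)

[Sh] Shin, S. W., Automorphic Plancherel density theorem, Israel J. Math. {\bf 192} (2012)

[W] Wang, L., The local and global ghost theorems in the non-generic case, arXiv:2609.16714

[WXZ] Wan, D., Xiao, L., Zhang, J., Slopes of eigencurves over boundary disks, arXiv:1407.0279

[Y] Ye, L., Slopes in eigenvarieties for definite unitary groups, arXiv:2004.12490

\end{document}
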